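\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\pp}{\mathfrak p}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\covol}{covol}

\begin{document}

\title{Non-escape of mass for orthogonal groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We rule out escape of mass for Hecke cusp forms on the special orthogonal group of any non-split quadratic space over a number field. This includes every signature $(a,b)$ with $|a-b|\geq 2$, and in particular the orthogonal modular varieties of dimension at least $4$. The mass high in the cusps decays at a polynomial rate, uniformly in the spectral parameter and in the weight. No bound towards the Ramanujan conjecture is used. The proof combines an Euler product argument, resembling one in the theory of Bost-Connes-Marcolli systems, with a positive commutator estimate for Kneser's neighbour operator.
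\end{abstract}

\section{Introduction}

In 1994 Rudnick and Sarnak \cite{RS} conjectured that the $L^2$-mass of Laplace eigenfunctions on a negatively curved manifold becomes equidistributed. Lindenstrauss \cite{Li} proved this for Hecke eigenfunctions on compact arithmetic surfaces. On the modular surface his method shows that every limit is a multiple of the hyperbolic measure, but it allows part of the mass to disappear into the cusp. Soundararajan \cite{So} excluded this \emph{escape of mass}, using the multiplicativity of the Fourier coefficients.

The same question arises on every noncompact arithmetic quotient. It is a necessary part of the equidistribution problem for locally symmetric spaces formulated in \cite[Problem 1.5]{SV1}, and the higher rank theorems of Silberman and Venkatesh \cite{SV2} and of Anantharaman and Silberman \cite{AS} concern compact quotients. Zaman \cite{Za} extended Soundararajan's theorem to $SL_2$ over number fields. De Faveri and Shem-Tov \cite{FS1} treated a quotient of hyperbolic $4$-space, and in \cite{FS2} they combined this with \cite{SS} to obtain equidistribution for certain lifts. Without Hecke operators, Cohen, Li and Tao \cite{CLT} showed that on a finite-area surface not all of the mass escapes. These results on escape of mass all concern groups of rational rank one. We know of no published result that excludes it, for all Hecke cusp forms, on an orthogonal group of higher rational rank.

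Our method has a parallel in a different subject. Abouamal \cite{Ab}, following Neshveyev \cite{Ne} and Laca, Larsen and Neshveyev \cite{LLN}, classifies equilibrium states of the Bost-Connes-Marcolli system of $GSp_4$ with two tools. A polynomial identity between Hecke operators removes the singular matrices. A product of commuting projections, one for each prime, is then applied to a function twisted by a character. Each prime shrinks the function by a definite amount, and the resulting Euler product tends to zero because the partition function diverges. Both tools have analogues in our proof. A cusp form whose mass lingers in a cusp behaves like an equilibrium state at very high temperature, and the characters will be $q^{i\theta}$, where $q$ is the norm of a prime.

In this paper we settle the problem for the group $SO(V)$, where $V$ is any quadratic space over a number field whose anisotropic kernel has dimension at least $2$. There is no restriction on the rank. Theorem \ref{main} states that every Hecke cusp form $\varphi$ satisfies
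\[
\int_{X_{\leq\epsilon}}|\varphi|^2\leq C\,\epsilon^{c}\,\norm{\varphi}^2,
\]
where $X_{\leq \epsilon}$ is the part of the automorphic quotient where the associated lattice has a nonzero vector of length at most $\epsilon$. The exponent $c>0$ is explicit and depends only on $\dim V$, and $C$ does not depend on $\varphi$. Split quadratic spaces are not covered; see Remark \ref{split}.

Two difficulties have no counterpart on the modular surface. First, there are cusps of several kinds, and unfolding along one of them covers the quotient with unbounded multiplicity. We work in a window around a worst height, where the multiplicity is one (Proposition \ref{window}). The choice of a worst height goes back to \cite{So}. Second, many Hecke neighbours of a point in a cusp lie at the same height as the point. They define a Hecke operator of a Levi subgroup, whose norm may be a large power of $q$, and such a loss would make the Euler product converge. We show that the \emph{commutators} of this operator are bounded independently of $q$ (Corollary \ref{comm}). A positive commutator argument in the spirit of Mourre \cite{Mo} then gives a local inequality in which neither this operator's norm nor the size of the Hecke eigenvalues appears (Proposition \ref{local}). This is the main new ingredient.

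\subsection*{Notations and conventions}
\hfill\\
$F$ is a number field, with ring of integers $\OO$ and ad\`ele ring $\A=F_\infty\times\A_f$;\\
for a prime $\pp$, we write $\OO_\pp\subset F_\pp$ for the completions, $\varpi$ for a uniformizer and $q$ for the norm of $\pp$; a bar denotes reduction modulo $\varpi$;\\
$V$ is a nondegenerate quadratic space over $F$, with bilinear form $(\cdot,\cdot)$, dimension $N$ and Witt index $r\geq1$; \emph{we assume throughout that $N-2r\geq 2$}; when $r=0$ the quotient is compact and there is nothing to prove;\\
a subspace is called isotropic if the form vanishes identically on it;\\
we put $n=\lfloor N/2\rfloor$, $d=2^n n!$, $\delta=1/(4Nd)$ and $b_k=k(N-k)$;\\
the constants $c,C>0$, and those implied by $O(\cdot)$ and $\ll$, depend only on $V$ and on the lattice, norm and set $\Sigma$ fixed below. They never depend on the cusp form or on the prime.

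\section*{Background}

\subsection{Hecke cusp forms}\label{forms}
Let $G=SO(V)$. Fix an $\OO$-lattice $\Lambda\subset V$ with $(\Lambda,\Lambda)\subset\OO$. Fix a finite set $\Sigma$ of primes containing the divisors of $2$ and the primes at which $\Lambda_\pp$ is not self-dual. For $\pp\notin\Sigma$ let $K_\pp$ be the stabilizer of $\Lambda_\pp$ in $G(F_\pp)$. We put
\[
K^\Sigma=\prod_{\pp\notin\Sigma}K_\pp,\qquad X=G(F)\backslash G(\A)/K^\Sigma .
\]

\begin{definition}
A \emph{Hecke cusp form} is a nonzero cuspidal $\varphi\in L^2(X)$ that is an eigenfunction of the spherical Hecke algebra of $G(F_\pp)$ for every $\pp\notin\Sigma$.
\end{definition}

Nothing is required at infinity or at $\Sigma$, so Maass forms and holomorphic forms of all weights are included. We need three standard facts.

\begin{enumerate}
\item[(a)] The convolution of a cuspidal $L^2$-function with a compactly supported smooth function is rapidly decreasing \cite{Go}. Convolving on $G(F_\infty)\times\prod_{\pp\in\Sigma}G(F_\pp)$, we see that every Hecke cusp form is an $L^2$-limit of rapidly decreasing ones.
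\item[(b)] For $\pp\notin\Sigma$, the representation of $G(F_\pp)$ generated by a Hecke cusp form is irreducible and spherical. It is a subquotient of an unramified principal series, so its space of Iwahori-fixed vectors has dimension at most the order of the Weyl group, hence at most $d$ \cite{Ca}.
\item[(c)] The set $G(F_\pp)/K_\pp$ is the set of self-dual lattices in $V\otimes F_\pp$. Two of them, $L$ and $L'$, are \emph{neighbours} if $L/(L\cap L')\cong\OO_\pp/\varpi$. This relation is symmetric. The neighbours of $L$ correspond bijectively to the isotropic lines $\ell\subset\bar L$. Here $\ell$ is the image of $\varpi L'$, and $L\cap L'$ is the preimage of $\ell^\perp$ \cite[Chapter 3]{CL}.
\end{enumerate}

The \emph{Kneser operator} $\mathcal T_\pp$ is $q^{-(N-2)/2}$ times the sum over neighbours. It is self-adjoint. Its eigenvalue $\lambda_\pp$ on a Hecke cusp form is real and $O(q^N)$.

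\subsection{Covolumes}
Fix a Euclidean norm $|\cdot|$ on $V\otimes_\Q\R$ that has an orthonormal basis in which the form $\mathrm{Tr}_{F/\Q}(\cdot,\cdot)$ is diagonal with entries $\pm1$. To $g\in G(\A)$ we attach the lattice $L_g=V\cap g_f\hat\Lambda$, with the norm $|v|_g=|g_\infty^{-1}v|$. Let $X_{\leq\epsilon}\subset X$ be the set where $L_g$ has a nonzero vector of length at most $\epsilon$. By Mahler's criterion \cite{Bo}, its complement is relatively compact.

For an $F$-subspace $W\subset V$ we put $\deg_g W=-\log\covol(L_g\cap W)$. Then $\deg_g0=0$, and $\deg_gV$ does not depend on $g$. We have
\begin{gather}
\deg_gW_1+\deg_gW_2\leq\deg_g(W_1\cap W_2)+\deg_g(W_1+W_2),\label{sub}\\
\deg_gW^\perp=\deg_gW+O(1).\label{dual}
\end{gather}
The first relation is the submodularity of covolumes \cite[Lemma 5.6]{EMM}. For the second, let $L_g^\#$ be the dual of $L_g$ under the trace form. It contains $L_g$ with an index independent of $g$. By our choice of norm, an isometry carries $L_g^\#\cap W^\perp$ onto the part of the Euclidean dual of $L_g$ orthogonal to $W$. That lattice has covolume $\covol(L_g\cap W)/\covol(L_g)$.

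\subsection{Products of contractions}
The following lemma supplies the local factors of our Euler product. It is a variant of the detectability lemma; compare \cite{AAV}.

\begin{lem}\label{contr}
Let $C_0,\dots,C_d$ be self-adjoint operators with $0\leq C_j\leq1$ and $\sum_j(1-C_j)\geq\kappa$. Then $\norm{C_d\cdots C_0}^2\leq1-\kappa/(d+1)^2$.
\end{lem}

\begin{proof}
Let $x_0$ be a unit vector, $x_{j+1}=C_jx_j$ and $\epsilon_j^2=\ip{(1-C_j)x_j}{x_j}$. Then $\norm{x_{j+1}}^2\leq\norm{x_j}^2-\epsilon_j^2$ and $\norm{x_{j+1}-x_j}\leq\epsilon_j$. The second bound gives $\norm{(1-C_j)^{1/2}x_0}\leq\epsilon_0+\dots+\epsilon_j$. Hence
\[
\kappa\leq(d+1)^2\sum_j\epsilon_j^2\leq(d+1)^2\big(1-\norm{x_{d+1}}^2\big).\qedhere
\]
\end{proof}

\section{Hecke operators in a cusp of the orthogonal group}

\subsection{The parabolic subgroup}
Throughout this section $W\subset V$ is an isotropic subspace of dimension $1\leq k\leq r$, and $P\subset G$ is its stabilizer. We put $m=N-2k\geq2$ and
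\[
Y=P(F)\backslash G(\A)/K^\Sigma,\qquad h(g)=\deg_g(W)/b_k\quad(g\in Y).
\]
Since $G(F)$ is transitive on isotropic subspaces of dimension $k$, the fibre of $Y\to X$ over $g$ is the set of these subspaces. We give $Y$ the measure that is counting measure on the fibres.

Call $\pp\notin\Sigma$ \emph{admissible} if the anisotropic kernel of $V$ has an isotropic vector over $F_\pp$. If $N-2r\geq3$, every $\pp\notin\Sigma$ is admissible. If $N-2r=2$, the admissible primes are those that split in a certain quadratic extension. In both cases there are $\gg x/\log x$ admissible primes of norm at most $x$, for large $x$.

Fix an admissible $\pp$. Write $\Lambda_\pp=W_0\oplus\Lambda_0\oplus W_0'$, where $W_0=\Lambda_\pp\cap W_\pp$, the lattice $W_0'$ is isotropic and dual to $W_0$, and $\Lambda_0$ is orthogonal to both. Let $V_0=\Lambda_0\otimes F_\pp$, $\bar W=W_0/\varpi W_0$ and $\bar V_0=\Lambda_0/\varpi\Lambda_0$. By admissibility, $\bar V_0$ contains a hyperbolic plane.

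We have $P(F_\pp)=MU$ with $M=GL(W_\pp)\times SO(V_0)$. The group $U$ consists of pairs $(y,z)$ with $y\in W_\pp\otimes V_0$ and $z\in\wedge^2W_\pp$. The elements $(0,z)$ are central, and
\begin{equation}\label{heis}
\big[(w\otimes c,0),(w'\otimes c',0)\big]=\big(0,(c,c')\,w\wedge w'\big).
\end{equation}
For a lattice $W_1\subset W_\pp$ and an integral lattice $\Lambda_1\subset V_0$, let $U(W_1,\Lambda_1)$ be the subgroup defined by $y\in W_1\otimes\Lambda_1$ and $z\in\wedge^2W_1$. The group $M$ permutes these subgroups through its action on lattices. With $U_0=U(W_0,\Lambda_0)$ and $K_M=M\cap K_\pp$, we have $P(F_\pp)\cap K_\pp=K_MU_0$. The modulus character of $P(F_\pp)$ is $\delta_P(a,c)=|\det a|_\pp^{N-k-1}$.

By the Iwasawa decomposition, we may represent points of $Y$ by elements whose $\pp$-component lies in $P(F_\pp)$. Right translation, normalized as
\[
(\tau(a)f)(g)=\delta_P(a)^{-1/2}f(ga),
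\]
is a unitary representation $\tau$ of $P(F_\pp)$ on the square integrable functions of such elements modulo $P(F)$. Here $P(F_\pp)$ carries left Haar measure. The space $\HH=L^2(Y)$ is the space of $K_MU_0$-fixed vectors in $\tau$. We write $\Pi$ for the orthogonal projection onto the $U_0$-fixed vectors. It preserves the space $\tau^{K_M}$ of $K_M$-fixed vectors.

\subsection{Decomposition of the Kneser operator}
For a line $\ell\subset\bar W$, let $W_\ell\supset W_0$ be the lattice with $W_\ell/W_0=\varpi^{-1}\ell$, and choose $a_\ell\in GL(W_\pp)$ with $a_\ell W_0=W_\ell$. For an isotropic line $e\subset\bar V_0$, choose $c_e\in SO(V_0)$ carrying $\Lambda_0$ to the corresponding neighbour. Let $\zeta\in GL(W_\pp)$ be the scalar $\varpi^{-1}$. On $\tau^{K_M}$ we define
\[
\tilde A=q^{-(k-1)/2}\sum_\ell\tau(a_\ell),\qquad
\tilde B=q^{-(m-2)/2}\sum_e\tau(c_e),\qquad \tilde Z=\tau(\zeta).
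\]
These belong to the spherical Hecke algebra of $M$, which is commutative. So they commute with one another and with their adjoints. Moreover $\tilde B$ is self-adjoint and $\tilde Z$ is unitary. Conjugation by $a_\ell$ or $\zeta$ enlarges $U_0$, so $\tilde A$ and $\tilde Z$ preserve $\HH$. We put
\[
A=\tilde A|_\HH,\qquad Z=\tilde Z|_\HH,\qquad B=\Pi\tilde B|_\HH .
\]
Thus $Z$ is an isometry commuting with $A$, and $ZZ^*$ is the projection onto the vectors of $\HH$ fixed by $\zeta U_0\zeta^{-1}$.

The following decomposition is an instance of the splitting of Hecke operators over a parabolic subgroup; see \cite{An}.

\begin{prop}\label{split-op}
On $Y$ we have $\mathcal T_\pp=A+B+A^*$.
\end{prop}

\begin{proof}
The isotropic lines $\ell\subset\bar\Lambda_\pp$ are of three kinds. If $\ell\subset\bar W$, the neighbour is $a_\ell\Lambda_\pp$, and its intersection with $W_\pp$ is larger than $W_0$. Since $\delta_P(a_\ell)=q^{N-k-1}$, these neighbours contribute $A$.

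If $\ell$ lies in $\bar W^\perp$ but not in $\bar W$, the intersection is $W_0$. Such a line projects to an isotropic line $e\subset \bar V_0$. The $q^k$ lines above $e$ form one $U_0$-orbit, which contains the line of $c_e\Lambda_\pp$. They contribute $q^{k-(N-2)/2}\Pi\tau(c_e)$, and the sum over $e$ is $B$.

For the remaining lines the intersection is smaller than $W_0$. The neighbour relation is symmetric, so they contribute the adjoint of $A$.
\end{proof}

Each of $A,A^*,B,Z,Z^*$ is a finite sum, with positive coefficients, over lattices at distance $O(1)$ from the given one. So they act on arbitrary functions on $Y$. They involve only the $\pp$-component, and \emph{the operators attached to different primes commute}. If $z\in\mathbb C$ and $w=q^{z/b_k}$, then multiplication by $e^{zh}$ commutes with $B$, and
\begin{equation}\label{shift}
Ae^{zh}=w\,e^{zh}A,\qquad A^*e^{zh}=w^{-1}e^{zh}A^*,\qquad Z^*e^{zh}=w^{-k}e^{zh}Z^*.
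\end{equation}

\begin{lem}\label{poly}
For every Hecke cusp form $\varphi$ there is a polynomial $Q_\pp$ of degree at most $d$, whose largest coefficient has modulus $1$, such that $Q_\pp(Z^*)\varphi=0$ on $Y$.
\end{lem}

\begin{proof}
Let $J\subset K_\pp$ be the stabilizer of $\bar W$. The operator $Z^*$ is the restriction of the operator
\[
f\mapsto\delta_P(\zeta)^{1/2}\int_{U_0}f(\,\cdot\,u\zeta^{-1})\,du
\]
on functions on $G(\A)$. By the Iwahori factorization of $J$, this operator preserves the $J$-fixed vectors in the representation generated by $\varphi$. They form a space of dimension at most $d$, by \S\ref{forms}(b). We take a multiple of the characteristic polynomial.
\end{proof}

For $w\in\mathbb C^\times$ we put
\begin{equation}\label{relations}
R_\pp(w)=w^{-1}A+(B-\lambda_\pp)+wA^*,\qquad S_\pp(w)=Q_\pp(w^kZ^*).
\end{equation}
By \eqref{shift}, both operators annihilate the function $e^{zh}\varphi$ when $w=q^{z/b_k}$.

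\subsection{Commutator estimates}
The norms of $A$ and $B$ can be large powers of $q$. The parts of $\tilde A^*$ and $\tilde B$ that leave $\HH$ are, however, uniformly bounded.

\begin{lem}\label{boundary}
For $x\in\HH$ we have
\begin{enumerate}
\item $\norm{(1-\Pi)\tilde Bx}\leq\sqrt3\,\norm x$;
\item $\norm{(1-ZZ^*)x}\ll\norm{(1-\Pi)\tilde A^*x}\leq\sqrt3\,\norm x$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The vector $\tau(c_e)x$ is fixed by $U(W_0,\Lambda_0\cap c_e\Lambda_0)$. This subgroup is normal in $U_0$, with quotient $\bar W\otimes(\bar V_0/e^\perp)$. Two such subgroups with $e\neq e'$ generate $U_0$. Hence the vectors $(1-\Pi)\tau(c_e)x$ are pairwise orthogonal. There are at most $3q^{m-2}$ isotropic lines in $\bar V_0$, and (1) follows.

(2) For a hyperplane $H\subset\bar W$, let $a_H$ carry $W_0$ onto the preimage of $H$, and put $x_H=(1-\Pi)\tau(a_H)x$. Then $(1-\Pi)\tilde A^*x=q^{-(k-1)/2}\sum_Hx_H$. We claim that
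\begin{equation}\label{gram}
\tfrac23\sum_H\norm{x_H}^2\leq\Big\|\sum_Hx_H\Big\|^2\leq2\sum_H\norm{x_H}^2 .
\end{equation}
The group $U(a_HW_0,\Lambda_0)$ fixes $x_H$ and contains the kernel of the reduction $U_0\to\bar U$. So all the $x_H$ lie in a representation of the finite group $\bar U$, and $x_H$ is fixed by the pairs $(y,z)$ with $y\in H\otimes\bar V_0$ and $z\in\wedge^2H$. We identify characters of vector spaces over the residue field with linear forms. A character of the central subgroup $\wedge^2\bar W$ is then an alternating form $\omega$ on $\bar W$. It suffices to prove \eqref{gram} for the components $x_H^\omega$, for each $\omega$.

If $\omega=0$, then $x_H^\omega$ is a sum of eigenvectors for nontrivial characters of $\bar W\otimes\bar V_0$ that vanish on $H\otimes\bar V_0$. Such a character determines $H$, so the $x_H^\omega$ are pairwise orthogonal.

Let $\omega\neq0$. Then $x_H^\omega=0$ unless $\omega$ vanishes on $\wedge^2H$. This forces $\omega$ to have rank $2$ and $H$ to contain its radical, which leaves at most $q+1$ hyperplanes. Choose $f,f'\in\bar V_0$ with $(f,f)=0$ and $(f,f')=1$. The elements $(w\otimes f,0)$ form an abelian subgroup of $\bar U$, with characters $\eta\in\bar W^*$. The component $x_H^{\omega,\eta}$ vanishes unless $\eta$ lies in the line $H^\perp\subset\bar W^*$.

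For $w\in H$, the element $(w\otimes f',0)$ fixes $x_H^\omega$. By \eqref{heis} it translates $\eta$ by $\pm\omega(w,\cdot)$, and these translations are transitive on $H^\perp$. Therefore $\norm{x_H^{\omega,\eta}}^2=q^{-1}\norm{x_H^\omega}^2$ for each of the $q$ elements $\eta\in H^\perp$. A nonzero $\eta$ determines $H$. So the components with $\eta\neq0$ contribute exactly $(1-q^{-1})\sum_H\norm{x_H^\omega}^2$ to $\norm{\sum_Hx_H^\omega}^2$. By Cauchy-Schwarz, those with $\eta=0$ contribute at most $(1+q^{-1})\sum_H\norm{x_H^\omega}^2$. As $q\geq3$, this proves \eqref{gram}.

Since $x$ is $K_M$-fixed, all the norms $\norm{x_H}$ equal one number $\epsilon\leq\norm x$. It is the distance from $x$ to the vectors fixed by $U(W_\ell,\Lambda_0)$, for any line $\ell$. The number of hyperplanes lies between $q^{k-1}$ and $\frac32q^{k-1}$, so
\[
\tfrac23\epsilon^2\leq\norm{(1-\Pi)\tilde A^*x}^2\leq3\epsilon^2 .
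\]
Finally, let $\ell_1,\dots,\ell_k$ span $\bar W$. By \eqref{heis}, every element of $\zeta U_0\zeta^{-1}=U(\varpi^{-1}W_0,\Lambda_0)$ is a product of at most $2k^2$ elements of the groups $U(W_{\ell_i},\Lambda_0)$: we use $k$ factors for $y$ and $\binom k2$ commutators for $z$. Each factor moves $x$ by at most $2\epsilon$. Averaging over the group gives $\norm{(1-ZZ^*)x}\leq4k^2\epsilon$.
\end{proof}

\begin{cor}\label{comm}
We have $0\leq A^*A-AA^*\leq3$ and $\norm{[B,A]}\leq3$. Moreover
\begin{equation}\label{coercive}
\norm x\ll\norm{Ax}+\norm{Z^{*d}x}\qquad(x\in\HH).
\end{equation}
\end{cor}

\begin{proof}
Since $\tilde A$ is normal and $A^*=\Pi\tilde A^*$,
\begin{equation}\label{hypo}
\norm{Ax}^2-\norm{A^*x}^2=\norm{(1-\Pi)\tilde A^*x}^2 .
\end{equation}
Since $\tilde A$ commutes with $\tilde B$, we have $[B,A]=\Pi\tilde A(1-\Pi)\tilde B$ on $\HH$. The first two claims now follow from Lemma \ref{boundary}.

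The same lemma and \eqref{hypo} give $\norm{(1-ZZ^*)x}\ll\norm{Ax}$. Next,
\[
AZ^*=Z^*A-Z^*A(1-ZZ^*).
\]
The adjoint of $Z^*A(1-ZZ^*)$ is $(1-ZZ^*)A^*Z=\Pi\tilde Z(1-\Pi)\tilde A^*$, which has norm at most $\sqrt3$. It follows that $\norm{AZ^*x}\ll\norm{Ax}$. By induction, $\norm{(1-ZZ^*)Z^{*j}x}\ll\norm{Ax}$ for $j<d$. Now use
\[
\norm x^2=\sum_{j<d}\norm{(1-ZZ^*)Z^{*j}x}^2+\norm{Z^{*d}x}^2.\qedhere
\]
\end{proof}

\subsection{The local inequality}
We now show that no vector is close to solving the equations \eqref{relations} for $d+1$ different twists at once. Put
\[
\Delta_\pp(w)=R_\pp(w)^*R_\pp(w)+S_\pp(w)^*S_\pp(w),\qquad C_\pp(w)=(1+\Delta_\pp(w))^{-1}.
\]
The contraction $C_\pp(w)$ plays the role of the local projection in \cite{Ab}.

\begin{prop}\label{local}
Let $\rho\geq1$ and $0<\sigma\leq1$. Let $w_j=\rho\xi_j$ for $0\leq j\leq d$, where $|\xi_j|=1$ and $|\xi_i^k-\xi_j^k|\geq\sigma$ for $i\neq j$. Then
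\[
\sum_{j=0}^d\big(1-C_\pp(w_j)\big)\geq c\,\sigma^{2d}\rho^{-2Nd}.
\]
\end{prop}

\begin{proof}
We drop the index $\pp$ and write $R_j,S_j,C_j$ for the values at $w_j$. Let $x$ be a unit vector and $\epsilon^2=\sum_j\ip{(1-C_j)x}{x}$. We may assume $\epsilon\leq1$. By the spectral theorem, the vectors $v_j=C_jx$ satisfy
\[
\norm{v_j}\leq1,\qquad\norm{x-v_j}\leq\epsilon,\qquad\norm{R_jv_j}\leq\epsilon,\qquad\norm{S_jv_j}\leq\epsilon .
\]
We shall use Lagrange interpolation in the following form. If a vector-valued polynomial of degree at most $l\leq d$ has norm at most $1$ at $l+1$ points of the unit circle with mutual distances $\gg\sigma$, then its coefficients are $O(\sigma^{-l})$.

\emph{Step 1: the Hecke polynomial.} Since $\norm{S_j}\ll\rho^{kd}$, we have $\norm{Q(\rho^k\xi_j^kZ^*)x}\ll\rho^{kd}\epsilon$ for every $j$. Interpolate at the points $\xi_j^k$, and take a coefficient of $Q$ of modulus $1$. We get $\norm{Z^{*a}x}\ll\sigma^{-d}\rho^{kd}\epsilon$ for some $a\leq d$. Hence
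\begin{equation}\label{step1}
\norm{Z^{*d}x}\ll\sigma^{-d}\rho^{kd}\epsilon .
\end{equation}

\emph{Step 2: a test vector.} Put $\Gamma=(1+A^*A)^{-1}$ and $E=A\Gamma$. Since $AA^*\leq A^*A$, both $A\Gamma^{1/2}$ and $A^*\Gamma^{1/2}$ are contractions. Therefore $E$, $EA$, $EA^*$ and $A^*E=1-\Gamma$ are contractions. By Corollary \ref{comm},
\[
\norm{AEv}^2\leq\norm{A^*Ev}^2+3\norm{Ev}^2\leq4\norm v^2 .
\]
The resolvent identity gives
\[
[B,E]=[B,A]\Gamma-E[B,A^*]E-EA^*[B,A]\Gamma,
\]
so $\norm{[B,E]}\leq9$. Now let $y=Ev_0$. Then
\[
(B-\lambda)y=[B,E]v_0+ER_0v_0-E(w_0^{-1}A+w_0A^*)v_0,
\]
which has norm $O(\rho)$. As $B-\lambda$ is self-adjoint and $Ay$, $A^*y$ have norm at most $2$, we conclude that $\norm{R_j^*y}\ll\rho$ for every $j$.

\emph{Step 3: the positive term.} By Step 2,
\[
\ip{R_jx}{y}=\ip{R_jv_j}{y}+\ip{x-v_j}{R_j^*y}=O(\rho\epsilon).
\]
On the other hand,
\[
w_j\ip{R_jx}{y}=\ip{Ax}{y}+w_j\ip{(B-\lambda)x}{y}+w_j^2\ip{A^*x}{y}.
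\]
We have $|\xi_i-\xi_j|\geq\sigma/k$. Interpolating at $\xi_0,\xi_1,\xi_2$ gives $\ip{Ax}{y}=O(\sigma^{-2}\rho^2\epsilon)$. But $\ip{Ax}{y}=\ip{x}{(1-\Gamma)v_0}$, so
\[
\ip{(1-\Gamma)x}{x}\ll\sigma^{-2}\rho^2\epsilon .
\]
By the spectral theorem, both $\norm{x-\Gamma x}^2$ and $\norm{A\Gamma x}^2$ are at most $\ip{(1-\Gamma)x}{x}$. Applying \eqref{coercive} to $\Gamma x$ and using \eqref{step1}, we obtain
\[
1\ll\sigma^{-1}\rho\,\epsilon^{1/2}+\sigma^{-d}\rho^{kd}\epsilon .
\]
Since $d\geq2$, this gives $\epsilon\gg\sigma^d\rho^{-Nd}$.
\end{proof}

\section{Mass distribution analysis}

\subsection{The height function}
For $0\neq W\neq V$ put $h(g,W)=\deg_g(W)/b_{\dim W}$, and define
\[
u(g)=\max\big\{0,\ \max_Wh(g,W)\big\}.
\]
This is a continuous function on $X$. Every subspace, including $0$ and $V$, satisfies $\deg_gW\leq b_{\dim W}\,u(g)+O(1)$. Concave weights such as $b_k$ were used for a similar purpose in \cite{EMM}. We put $\eta=1/(2N^2)$.

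\begin{lem}\label{height}
There is a constant $C_0$ such that the following hold for $T\geq C_0$.
\begin{enumerate}
\item If $u(g)\geq T$, there is a nonzero isotropic $W$ with $h(g,W)\geq u(g)-C_0$.
\item If $u(g)\leq(1+3\eta)T$, there is at most one subspace $W$ of each dimension with $h(g,W)\geq(1-3\eta)T$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a subspace attaining $u(g)$. By \eqref{dual}, after replacing it by its orthogonal complement if necessary, we get $W$ of dimension $k\leq N/2$ such that both $W$ and $W^\perp$ have degree at least $b_ku(g)-O(1)$. Suppose that $j=\dim(W\cap W^\perp)<k$. Then $\dim(W+W^\perp)=N-j$, and \eqref{sub} gives $2b_ku(g)\leq2b_ju(g)+O(1)$. Since $b_j\leq b_k-1$, this bounds $u(g)$.

(2) Suppose that two such subspaces of dimension $k$ meet in dimension $k-i$, with $i\geq1$. We have $b_{k-i}+b_{k+i}=2b_k-2i^2$, so \eqref{sub} gives
\[
b_k(1-3\eta)T\leq(b_k-1)(1+3\eta)T+O(1).
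\]
Since $6\eta b_k\leq3/4$, this bounds $T$.
\end{proof}

\subsection{The critical height}
Let $\varphi$ be a rapidly decreasing Hecke cusp form of norm $1$. For $t\geq0$ put
\[
\mu(t)=\norm{1_{u\geq t}\,\varphi},\qquad\gamma(t)=\delta(t-\sqrt t).
\]
The function $\mu e^\gamma$ is upper semicontinuous, equals $1$ at $t=0$, and tends to $0$ at infinity. Let $T$ be a point where it attains its maximum. Our aim is to bound $T$ independently of $\varphi$. We first show that a large $T$ produces an almost exact solution of the equations \eqref{relations} that is confined to a window of heights.

\begin{prop}\label{window}
Suppose that $T$ is large enough. There are an isotropic subspace $W$ of dimension $k\geq1$, a number $0<s<\delta$, and a nonzero $\psi\in L^2(Y)$ supported where $|h-T|\leq T$, with the following property. For every $\theta\in\R$ and every admissible $\pp$ with $q\leq T^{4d+2}$, the function $\psi_\theta=e^{i\theta(h-T)}\psi$ and the number $w=q^{(s+i\theta)/b_k}$ satisfy
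\[
\norm{R_\pp(w)\psi_\theta}+\norm{S_\pp(w)\psi_\theta}\ll e^{-c\sqrt T}\norm\psi .
\]
\end{prop}

\begin{proof}
Let $s=\gamma'(T)$. We have
\[
\gamma(t)=\gamma(T)+s(t-T)+\delta\frac{(\sqrt t-\sqrt T)^2}{2\sqrt T}.
\]
The maximality of $T$ therefore gives
\begin{equation}\label{tails}
e^{s(t-T)}\mu(t)\leq e^{-c\sqrt T}\mu(T)\qquad\text{if }t\geq0\text{ and }|t-T|\geq\eta T/2 .
\end{equation}
In particular, the set $\{T\leq u\leq(1+\eta)T\}$ carries mass at least $\mu(T)^2/2$. By Lemma \ref{height}(1) there is $k$ such that mass at least $\mu(T)^2/(2r)$ lies on points of this set having an isotropic subspace of dimension $k$ and height at least $T-C_0$. Fix an isotropic $W$ of that dimension, and form $Y$ and $h$ as in Section 2. For $j=1,2,3$ put
\[
\Omega_j=\big\{g\in Y:\ |h(g)-T|\leq j\eta T,\ \ u(g)\leq(1+j\eta)T\big\}.
\]
By Lemma \ref{height}(2), the map $Y\to X$ is injective on $\Omega_3$. Let $\Phi=e^{s(h-T)}\varphi$ and $\psi=1_{\Omega_2}\Phi$. The points just described lift to $\Omega_1$ with $h\geq T-C_0$, so $\norm\psi\gg\mu(T)$.

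We next bound $\Phi$ on $\Omega_3\setminus\Omega_1$. The part where $|h-T|>\eta T$ is covered by $O(T)$ sets $\{t\leq h<t+1\}$ with $|t-T|\geq\eta T/2$. Since $u\geq h$, the norm of $\Phi$ on each of them, inside $\Omega_3$, is at most $e^{s(t+1-T)}\mu(t)$. On the remaining part we have $h\leq(1+\eta)T<u$, so the norm is at most $e^{s\eta T}\mu((1+\eta)T)$. By \eqref{tails}, with a smaller $c$,
\begin{equation}\label{layer}
\norm{1_{\Omega_3\setminus\Omega_1}\Phi}\ll e^{-c\sqrt T}\norm\psi .
\end{equation}

Let $\mathcal R$ be $R_\pp(w)$ or $S_\pp(w)$. It annihilates $e^{i\theta(h-T)}\Phi$. The value $(\mathcal R\psi_\theta)(g)$ involves only points at which $h$ and $u$ differ from their values at $g$ by $O(\log q)=O(\log T)$. If these points lie all inside or all outside $\Omega_2$, the value is zero. Otherwise they all lie in $\Omega_3\setminus\Omega_1$. Replacing the coefficients of $\mathcal R$ by their absolute values gives an operator of norm $O(q^C)$ on $L^2(Y)$. Hence $\norm{\mathcal R\psi_\theta}\ll q^C\norm{1_{\Omega_3\setminus\Omega_1}\Phi}$. Since $q\leq T^{4d+2}$, the claim follows from \eqref{layer}, after decreasing $c$ once more.
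\end{proof}

\subsection{The Euler product}

\begin{prop}\label{bounded}
We have $T=O(1)$.
\end{prop}

\begin{proof}
Suppose that $T$ is large, and take $W,s,\psi$ from Proposition \ref{window}, scaled so that $\norm\psi=1$. Let $\mathcal P$ be the set of admissible primes of norm at most $T^{4d+2}$. For $0\leq j\leq d$ put
\[
\theta_j=\frac{j}{8(d+1)^2T},\qquad C_{\pp,j}=C_\pp\big(q^{(s+i\theta_j)/b_k}\big),\qquad\mathcal C_j=\prod_{\pp\in\mathcal P}C_{\pp,j}.
\]
The operators $C_{\pp,j}$ and $C_{\pp',j'}$ commute when $\pp\neq\pp'$. We estimate $\mathcal C_d\cdots\mathcal C_0\psi$ in two ways.

First, $(1-C_\pp(w))^2\leq\Delta_\pp(w)$, so Proposition \ref{window} gives
\[
\norm{\mathcal C_j\psi_{\theta_j}-\psi_{\theta_j}}\leq\sum_{\pp\in\mathcal P}\norm{(1-C_{\pp,j})\psi_{\theta_j}}\ll T^{4d+2}e^{-c\sqrt T}.
\]
Since $|h-T|\leq T$ on the support of $\psi$, we also have $\norm{\psi_{\theta_j}-\psi}\leq1/(8(d+1))$. Hence $\norm{\mathcal C_j\psi-\psi}\leq1/(2(d+1))$ for large $T$, and
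\begin{equation}\label{lower}
\norm{\mathcal C_d\cdots\mathcal C_0\psi}\geq\tfrac12 .
\end{equation}

Second, we apply Proposition \ref{local} with $\rho=q^{s/b_k}\leq q^\delta$ and $\xi_j=q^{i\theta_j/b_k}$. The arguments of the $\xi_j^k$ are $O(T^{-1}\log T)$ and differ by $\gg1/T$, so we may take $\sigma\gg1/T$. As $2Nd\delta=1/2$, we get
\[
\sum_j(1-C_{\pp,j})\geq c\,T^{-2d}q^{-1/2}.
\]
Regrouping the factors by primes and using Lemma \ref{contr}, we find
\[
\norm{\mathcal C_d\cdots\mathcal C_0}^2\leq\prod_{\pp\in\mathcal P}\norm{C_{\pp,d}\cdots C_{\pp,0}}^2\leq\prod_{\pp\in\mathcal P}\Big(1-\frac{c\,T^{-2d}}{(d+1)^2\sqrt q}\Big).
\]
Now $\sum_{\pp\in\mathcal P}q^{-1/2}\gg T^{2d+1}/\log T$. So the product is at most $\exp(-cT/\log T)$, which contradicts \eqref{lower} for large $T$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $V$ be a nondegenerate quadratic space of dimension $N$ over a number field, whose anisotropic kernel has dimension at least $2$. There is a constant $C$ such that every Hecke cusp form $\varphi$ on $SO(V)$, unramified outside $\Sigma$, satisfies
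\[
\int_{X_{\leq\epsilon}}|\varphi|^2\leq C\,\epsilon^{1/(4N^2d)}\,\norm\varphi^2\qquad(0<\epsilon\leq1).
\]
\end{thm}

\begin{proof}
By \S\ref{forms}(a) we may assume that $\varphi$ is rapidly decreasing and has norm $1$. By Proposition \ref{bounded}, $\mu(t)e^{\gamma(t)}\leq\mu(T)e^{\gamma(T)}\ll1$ for all $t\geq0$. Thus
\[
\mu(t)^2\ll e^{-2\delta(t-\sqrt t)}\ll e^{-\delta t}.
\]
If $0\neq v\in L_g$ has length at most $\epsilon$, then $\covol(L_g\cap Fv)\leq\covol(\OO v)\ll\epsilon$. Hence $u\geq N^{-1}\log(1/\epsilon)-O(1)$ on $X_{\leq\epsilon}$. The mass of this set is therefore $O(\epsilon^{\delta/N})$.
\end{proof}

\begin{cor}
For any sequence $\varphi_j$ of Hecke cusp forms of norm $1$ on $X$, every weak-$*$ limit of the measures $|\varphi_j|^2dg$ is a probability measure.
\end{cor}

\begin{proof}
By Theorem \ref{main} and Mahler's criterion, the sequence of measures is tight.
\end{proof}

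\begin{remark}
The hypothesis on $V$ holds as soon as its signature $(a,b)$ at one real place satisfies $|a-b|\geq2$. So the theorem applies to the orthogonal modular varieties of signature $(2,b)$ with $b\geq4$, such as the moduli spaces of polarized K3 surfaces, and to the spaces of Narain lattices of signature $(a+16,a)$ for every $a$. The case $N=5$, $r=1$ over $\Q$ is the type of group studied in \cite{FS1}. The bound is also uniform in the level at the primes of $\Sigma$.
\end{remark}

\begin{remark}\label{split}
For split forms, that is when $N-2r\leq1$, we do not obtain the theorem. The argument breaks down in the cusp attached to a maximal isotropic subspace. There $\bar V_0$ has no isotropic vector, and the proof of \eqref{gram} does not apply. The theorem also does not identify the limit measures. It shows that for non-split orthogonal groups, arithmetic quantum unique ergodicity is equivalent to the statement that every limit is proportional to the invariant measure.
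\end{remark}

\end{document}
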